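\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Minimal convex extensions and global regularity of optimal transport maps on non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quadratic optimal transport map from a bounded Lipschitz domain of $\R^n$ onto a bounded convex domain is H\"older continuous up to the boundary and belongs to $W^{1,1+\eps}$, for all densities bounded away from zero and infinity. The exponents depend only on the dimension and on the density bounds. This removes the convexity of the source from the global estimates of Caffarelli and of Savin and Yu, and answers a question of Mooney and Rakshit on Sobolev regularity in higher dimensions. The proof applies a volume balance to the minimal convex extension of the potential. It also covers mild cusps, whereas stronger cusps can make the map discontinuous at the boundary.
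\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be bounded open subsets of $\R^n$, $n\ge2$, carrying probability measures $\mu=f\,dx$ and $\nu=g\,dy$ such that
\begin{equation}\label{eq:dens}
\Lambda^{-1}\le f\le\Lambda\ \text{ on }X,\qquad \Lambda^{-1}\le g\le\Lambda\ \text{ on }Y.
\end{equation}
We study the behavior near $\partial X$ of the solution $T$ of the Monge problem
\begin{equation}\label{eq:monge}
\min_{T_\sharp\mu=\nu}\int_X|x-T(x)|^2\,d\mu(x).
\end{equation}
The target $Y$ is convex throughout, since otherwise $T$ may be discontinuous even inside $X$ \cite{Caf92a}. We refer to \cite{Vil03} for the general theory, and to \cite{CLLLW26,McR26} for recent work on non-convex targets.

\paragraph{Convex sources.}
Inside $X$, the shape of the source plays no role. The map is locally H\"older continuous \cite{Caf92a} and locally of class $W^{1,1+\eps}$ \cite{DF13,DFS13,Sch13}. If $X$ is convex too, both properties hold up to the boundary, by theorems of Caffarelli \cite{Caf92b} and of Savin and Yu \cite{SY20}. For better densities, much finer results are known \cite{Caf96,Urb97,CLW21,CT25}. The starting point of \cite{Caf92b} is that a convex source makes $\mu$ doubling on all ellipsoids centered in $\overline X$, however thin they are; see also \cite{JS22}.

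\paragraph{Non-convex sources.}
This doubling property can fail even when $\partial X$ is smooth. A thin ellipsoid may graze $X$ at its center and meet it substantially only near its ends. Accordingly, the known global results are restricted to special situations. In the plane, Figalli and Loeper \cite{FL09} prove that $T$ is continuous up to the boundary for any source. Andriyanova and Chen \cite{AC16} obtain H\"older continuity when the source is a convex domain with finitely many disjoint convex holes. There are also perturbative results, for nearly convex domains \cite{CLW19} and for maps close to the identity \cite{MO21}.

The closest work is that of Mooney and Rakshit \cite{MR24}. For a class of planar domains with convex holes, they prove the sharp estimate $T\in W^{1,p}(X)$, $p<2$. They ask \cite[Section 5]{MR24} for Sobolev regularity on a natural class of non-convex domains in higher dimensions, and for a larger class of sources in the plane.

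We answer both questions with the class of all Lipschitz domains. There exist $\alpha,\eps>0$ and $\gamma_0<1$, depending only on $n$ and $\Lambda$, such that
\begin{equation}\label{eq:main}
T\in C^{0,\alpha}(\overline X)\cap W^{1,1+\eps}(X)
\end{equation}
whenever $Y$ is convex and $X$ is Lipschitz, or merely of class $C^{0,\gamma}$ with $\gamma\ge\gamma_0$ (Theorems~\ref{thm:holder} and~\ref{thm:sobolev}). The source need not be connected. As far as we know, both parts of \eqref{eq:main} are new already for smooth planar sources and constant densities. We do not obtain sharp exponents, so \eqref{eq:main} does not contain the estimate of \cite{MR24} on the domains treated there.

\paragraph{Minimal extensions and volume balance.}
Our approach comes from the analysis of a finite difference scheme by Benamou and Duval \cite{BD19}. They extend the potential of $T$ to the whole plane in the minimal way, so that its subgradients fill exactly $\overline Y$. They then combine a one-sided estimate on the volume of subgradient images with mass conservation, and this takes the place of a comparison principle. The $C^1$ regularity of the extension is an input of their argument, taken from \cite{FL09}.

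Here we use the same two tools to prove regularity. After the background of \emph{Section~\ref{sec:ma}}, we describe in \emph{Section~\ref{sec:min}} the minimal extension and the convex subsets of $\oY$ on which its Fenchel gap is small. In \emph{Section~\ref{sec:holder}}, we take the mass that is sent into the core of one such set and translate it many times along an interior cone of $X$. The translates stay in $X$, so their images need room in $Y$. This forces a nearby set to be wider or much larger in volume. Iterating the alternative gives the H\"older estimate, with no doubling assumption on $\mu$.

\paragraph{Second derivatives.}
The interior $W^{2,1+\eps}$ estimate applies only on sections of the potential that are contained in $X$. On a non-convex domain, sections may be long and cross the boundary. In \emph{Section~\ref{sec:sobolev}} we adapt a counting argument of Mooney \cite{Moo15} to show that the points where this happens carry little of the Hessian. \emph{Section~\ref{sec:ex}} gives two examples which limit possible improvements of \eqref{eq:main}.

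\section{The Monge-Amp\`ere problem}\label{sec:ma}

\subsection{Brenier solutions and interior regularity}

We rely on two published results.

\begin{theorem}[\cite{Bre91}, {\cite[Th.~2.12]{Vil03}}]\label{thm:brenier}
Problem \eqref{eq:monge} has a unique solution $T$, up to a $\mu$-negligible set. It is the only map of the form $T=\nabla u_0$, with $u_0:\R^n\to\R\cup\{+\infty\}$ convex and lower semi-continuous, such that $T_\sharp\mu=\nu$.
\end{theorem}

A convex function $w$ satisfies $a\le\det D^2w\le b$ on an open set in the \emph{Aleksandrov sense} if $a|A|\le|\partial w(A)|\le b|A|$ for every Borel subset $A$. Here $|\cdot|$ is the Lebesgue measure.

\begin{theorem}[{\cite[Th.~1.1]{DFS13}}]\label{thm:dfs}
Let $\Omega$ be open and convex, with $B(0,1)\subseteq\Omega\subseteq B(0,n)$. Let $w\in C(\overline\Omega)$ be convex, vanish on $\partial\Omega$, and satisfy $\Lambda^{-2}\le\det D^2w\le\Lambda^2$ in the Aleksandrov sense. There exist $\eps_0\in(0,1]$ and $C_0$, depending only on $n$ and $\Lambda$, such that $w\in W^{2,1+\eps_0}(\Omega')$ and
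\[
\int_{\Omega'}|D^2w|^{1+\eps_0}\le C_0,\qquad \text{where }\Omega'=\{w<\tfrac12\min w\}.
\]
\end{theorem}

\subsection{Assumptions and notation}

\begin{definition}
Let $0<\gamma\le1$. The set $X$ is \emph{of class $C^{0,\gamma}$} if each point of $\partial X$ has a neighborhood (a \emph{chart}) in which, after a rigid motion, $X$ coincides with $\{x_n>\varphi(x_1,\dots,x_{n-1})\}$ for some $\gamma$-H\"older function $\varphi$. Lipschitz domains correspond to $\gamma=1$.
\end{definition}

In Sections~\ref{sec:min} to~\ref{sec:sobolev}, $X$ is of class $C^{0,\gamma}$, $Y$ is convex and \eqref{eq:dens} holds. We put
\[
s=(1-\gamma)/\gamma,\qquad d_X=\diam X,\qquad d_Y=\diam Y.
\]
Thus $s=0$ for a Lipschitz domain. The letters $c,C$ denote positive constants that depend only on $n,\Lambda,X,Y$.

A \emph{convex body} is a compact convex set with nonempty interior. Its support function is $\sigma_F(e)=\max_{y\in F}e\cdot y$, and its width in the direction $e$ is $w_e(F)=\sigma_F(e)+\sigma_F(-e)$. We use three classical facts \cite{Sch14}:
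\begin{itemize}
\item If $b$ is the centroid of $F$, then $-(F-b)\subseteq n(F-b)$.
\item There are a point $a$ and an ellipsoid $E$ centered at $0$ such that $a+E\subseteq F\subseteq a+nE$ (John's lemma).
\item The polar of such an ellipsoid satisfies $|E|\,|E^\circ|=|B(0,1)|^2$.
\end{itemize}

\section{Minimal Brenier solutions in $\R^n$}\label{sec:min}

\subsection{Definition}

Let $u_0$ be given by Theorem~\ref{thm:brenier}. Being convex and finite almost everywhere in the open set $X$, it is finite and continuous on $X$. Following \cite[Section 3]{BD19}, we define
\begin{equation}\label{eq:ext}
v(y)=\sup_{x\in X}\big(x\cdot y-u_0(x)\big)\quad(y\in\oY),\qquad
u(x)=\max_{y\in\oY}\big(x\cdot y-v(y)\big)\quad(x\in\R^n).
\end{equation}
Since $X$ is bounded and $u_0$ has an affine minorant, $v$ is finite, convex and Lipschitz on $\oY$. We call $u$ the \emph{minimal Brenier solution}. Its \emph{Fenchel gap} is
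\[
D(x,y)=u(x)+v(y)-x\cdot y\ \ge0,\qquad (x,y)\in\R^n\times\oY.
\]

\begin{proposition}\label{prop:ext}
The following properties hold.
\begin{enumerate}[(i)]
\item $u=u_0$ on $X$, so that $(\nabla u)_\sharp\mu=\nu$.
\item For all $x\in\R^n$, $\partial u(x)=\{y\in\oY: D(x,y)=0\}\neq\emptyset$.
\item $\Lambda^{-2}\le\det D^2u\le\Lambda^2$ on $X$ in the Aleksandrov sense.
\item If $y\in\partial u(x)$ and $y'\in\partial u(x')$, then $D(x,y')\le(x-x')\cdot(y-y')$.
\end{enumerate}
\end{proposition}

\begin{proof}
By definition, $u\le u_0$ on $X$. For a.e.\ $x\in X$, the point $y=\nabla u_0(x)$ lies in $\oY$ and $v(y)=x\cdot y-u_0(x)$, so $u(x)\ge u_0(x)$. Continuity gives (i).

Extended by $+\infty$ outside the convex set $\oY$, the function $v$ is convex and lower semi-continuous. It is therefore the conjugate of $u$, which gives (ii).

Since $v$ is differentiable a.e., almost every $y\in\oY$ belongs to $\partial u(x)$ for only one $x$. With (i), this gives $\nu(\partial u(A))=\mu(A)$ for Borel sets $A\subseteq X$. Then (iii) follows from $\partial u(A)\subseteq\oY$ and \eqref{eq:dens}.

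Finally, (iv) follows from the identity
\[
D(x,y')+D(x',y)-D(x,y)-D(x',y')=(x-x')\cdot(y-y').\qedhere
\]
\end{proof}

\subsection{Dual sections}

For $x\in\R^n$ and $h>0$, we consider the \emph{dual section}
\[
F(x,h)=\{y\in\oY:\ D(x,y)\le h\}.
\]
Because the extension is minimal, this convex set lies in $\oY$, so its $\nu$-measure is comparable to its volume.

\begin{lemma}\label{lem:vol}
Each $F(x,h)$ is a convex body. If $x\in X$ and $h\le H:=d_Xd_Y$, then $|F(x,h)|\ge(h/H)^n|Y|$.
\end{lemma}

\begin{proof}
Let $y_0\in\partial u(x)$. The function $D(x,\cdot)$ is convex and continuous on $\oY$, and vanishes at $y_0$. If it is bounded by $M\ge h$, then $F(x,h)\supseteq y_0+(h/M)(\oY-y_0)$. For $x\in X$, Proposition~\ref{prop:ext}(iv) gives $D(x,\cdot)\le H$ on $\partial u(X)$, which is dense in $\oY$. We may then take $M=H$.
\end{proof}

Let $F=F(x,h)$ have centroid $b$. We define its \emph{core} $F^\flat=b+\frac13(F-b)$ and the Borel set
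\[
Z(x,h)=\{z\in X:\ u\text{ is differentiable at }z\text{ and }\nabla u(z)\in F^\flat\}.
\]
Mass conservation gives
\begin{equation}\label{eq:massZ}
\mu(Z(x,h))=\nu(F^\flat)\ge\Lambda^{-1}3^{-n}|F|>0.
\end{equation}
The next lemma is a standard engulfing property. It uses only convexity.

\begin{lemma}\label{lem:engulf}
Let $m=2n+1$. For every $z\in Z(x,h)$,
\[
F(x,h)\subseteq F(z,mh),\qquad |(z-x)\cdot(y_1-y_2)|\le mh\quad\text{for all }y_1,y_2\in F(x,h).
\]
\end{lemma}

\begin{proof}
Write $F=F(x,h)$ and $y=\nabla u(z)$. Since $D(z,y)=0$, every $y'\in F$ satisfies
\begin{equation}\label{eq:three}
0\le D(z,y')=D(x,y')-D(x,y)-(z-x)\cdot(y'-y).
\end{equation}
In particular $(z-x)\cdot(y'-y)\le h$. The point $y''=y+\frac1{2n}(y-y')$ also lies in $F$, because
\[
y''-b=\Big(1+\frac1{2n}\Big)(y-b)-\frac1{2n}(y'-b)\in\tfrac12(F-b)+\tfrac12(F-b).
\]
Applying the previous bound to $y''$ gives $(z-x)\cdot(y-y')\le2nh$. Inserting this in \eqref{eq:three} proves the inclusion. Adding the first bound for $y_1$ and the second for $y_2$, and then exchanging $y_1$ and $y_2$, proves the inequality.
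\end{proof}

\section{H\"older regularity}\label{sec:holder}

We show that $\diam F(x,h)$ decays like a power of $h$. There are three steps.
\begin{enumerate}
\item Each small piece of $X$ can be translated inside $X$ along a cone of directions (Lemma~\ref{lem:cone}).
\item By a volume balance, a dual section is contained in another one, of comparable height, which is wider or has much larger volume (Proposition~\ref{prop:alt}).
\item In a chain of such sections, the volume can jump only in a fraction of the steps. The width grows in the others, so the first section is small (Proposition~\ref{prop:decay}).
\end{enumerate}
The constants of the argument depend only on $n$ and $\Lambda$:
\begin{equation}\label{eq:const}
\begin{gathered}
L=2m,\qquad K=L^{4n},\qquad \lambda=2^n(n+2)K,\qquad N=\lfloor\Lambda^4(6\lambda)^n\rfloor+1,\\
\eta=(11N)^{-n},\qquad \beta=\frac{\log(1+\eta)}{8n\log L}<\frac18,\qquad \gamma_0=\frac2{2+\beta}.
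\end{gathered}
\end{equation}
The condition $\gamma\ge\gamma_0$ is equivalent to $s\le\beta/2$.

\subsection{Admissible translations}

\begin{lemma}\label{lem:cone}
There exist $\rho,c_0\in(0,\frac12]$ with the following property. For each half-open cube $Q$ of the grid $\rho\mathbb Z^n$, there is a unit vector $e_Q$ such that
\[
(X\cap Q)+te\subseteq X\qquad\text{whenever }0<t\le\rho,\quad|e|=1,\quad|e-e_Q|\le c_0t^s.
\]
\end{lemma}

\begin{proof}
Cover $\partial X$ by finitely many charts, and let $M$ bound the H\"older constants of their functions $\varphi$. For small $\rho$, the closed $\rho$-neighborhood of any cube meeting $X$ lies either in $X$ or in one chart. In the first case any $e_Q$ will do.

In the second case, let $e_Q$ be the last coordinate vector of the chart. The translation by $te$ raises $x_n$ by at least $t/2$. It changes $\varphi$ by at most $M(c_0t^{1+s})^\gamma=Mc_0^\gamma t$. It suffices to choose $c_0$ with $Mc_0^\gamma\le1/2$.
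\end{proof}

\subsection{A volume balance}

\begin{proposition}\label{prop:alt}
Let $c_1=\rho/(9mN)$. Let $F=F(x,h)$ and $\theta\in(0,\frac14]$ satisfy
\begin{equation}\label{eq:hyp}
2\theta\le c_0(h/d_Y)^s,\qquad h\le c_1\theta\diam F.
\end{equation}
Then there is $z\in X$ such that $F'=F(z,Lh)$ contains $F$ and at least one of the following holds.
\begin{enumerate}[(a)]
\item $|F'|\ge K|F|$.
\item For some unit vector $e$, one has $w_e(F)\ge\theta\diam F$ and $\sigma_{F'}(e)\ge\sigma_F(e)+w_e(F)/(3N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z=Z(x,h)$, and put $F_z=F(z,Lh)$ for $z\in Z$. By Lemma~\ref{lem:engulf}, $F_z\supseteq F$. Assume by contradiction that both (a) and (b) fail for every $F_z$. Since (a) fails, Lemma~\ref{lem:bodies}(i) in the Appendix gives
\begin{equation}\label{eq:sharp}
F_z\subseteq F^\sharp:=b+\lambda(F-b)\qquad\text{for all }z\in Z,
\end{equation}
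where $b$ is the centroid of $F$.

\smallskip\noindent\emph{The translates.}
Fix a cube $Q$ meeting $Z$. Rotate $e_Q$ towards the line spanned by a diameter of $F$, by the angle $2\theta$ or until it reaches that line. Since $\sin2\theta\ge\theta$, we obtain a unit vector $e$ with
\[
|e-e_Q|\le2\theta,\qquad w:=w_e(F)\ge\theta\diam F.
\]
Set $\tau=3mh/w$ and
\[
A_{Q,j}=(Z\cap Q)+j\tau e,\qquad j=1,\dots,N.
\]
We have $\tau\ge h/d_Y$, and $N\tau\le\rho/3$ by \eqref{eq:hyp}. The first condition in \eqref{eq:hyp} and Lemma~\ref{lem:cone} then show that $A_{Q,j}\subseteq X$.

Let $y_1$ and $y_2$ respectively maximize and minimize $e\cdot y$ over $F$, so that $e\cdot(y_1-y_2)=w$. By Lemma~\ref{lem:engulf}, every $\xi\in A_{Q,j}$ satisfies
\[
(3j-1)mh\le(\xi-x)\cdot(y_1-y_2)\le(3j+1)mh.
\]
Hence $A_{Q,1},\dots,A_{Q,N}$ are pairwise disjoint.

\smallskip\noindent\emph{Their images.}
We claim that
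\begin{equation}\label{eq:trap}
\partial u(z+te)\subseteq F_z\qquad\text{for all }z\in Z\cap Q\text{ and }0<t\le N\tau.
\end{equation}
Let $y_t\in\partial u(z+te)$. By Proposition~\ref{prop:ext}(ii), it maximizes over $\oY$ the concave function
\[
\psi(y)=t\,e\cdot y-D(z,y),
\]
which differs from $-D(z+te,y)$ by a constant. Lemma~\ref{lem:engulf} gives $D(z,y_1)\le mh$. If $y_t\notin F_z$, then $D(z,y_t)>2mh$, so the segment $[y_1,y_t]$ contains a point $y^*$ with $D(z,y^*)=2mh$. By concavity $\psi(y^*)\ge\psi(y_1)$. Therefore
\[
e\cdot(y^*-y_1)\ge\frac{D(z,y^*)-D(z,y_1)}{t}\ge\frac{mh}{N\tau}=\frac w{3N}.
\]
As $y^*\in F_z$, this is alternative (b), which we have excluded. This proves \eqref{eq:trap}.

\smallskip\noindent\emph{The balance.}
Carry out this construction in every cube meeting $Z$, and let $A$ be the union of all the sets $A_{Q,j}$. By \eqref{eq:sharp} and \eqref{eq:trap}, $\partial u(A)\subseteq F^\sharp$. Hence
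\[
\mu(A)\le\nu(F^\sharp)\le\Lambda\lambda^n|F|.
\]
On the other hand, $A_{Q,j}$ lies within distance $\rho/3$ of $Q$, and a closed ball of radius $\rho/3$ meets at most $2^n$ cubes. So each point belongs to at most $2^n$ of the sets $A_{Q,j}$. Since $A_{Q,j}\subseteq X$, we have $\mu(A_{Q,j})\ge\Lambda^{-2}\mu(Z\cap Q)$. With \eqref{eq:massZ}, this gives
\[
\mu(A)\ge2^{-n}N\Lambda^{-2}\mu(Z)\ge6^{-n}N\Lambda^{-3}|F|.
\]
The two bounds imply $N\le\Lambda^4(6\lambda)^n$, contrary to \eqref{eq:const}.
\end{proof}

\subsection{Decay of the dual sections}

The point $z$ of Proposition~\ref{prop:alt} may be far from $x$, so the direction $e$ may change at each step. We measure the progress made in (b) by a single quantity,
\[
\Phi_\theta(F)=\big|F+\theta\diam(F)\,\overline B(0,1)\big|,
\]
which is nondecreasing under inclusion.

\begin{lemma}\label{lem:Phi}
In case (b) of Proposition~\ref{prop:alt}, $\Phi_\theta(F')\ge(1+\eta)\Phi_\theta(F)$.
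\end{lemma}

\begin{proof}
Let $G$ and $G'$ be the sums of $F$ and $F'$ with the closed ball of radius $\theta\diam F$ centered at $0$. Then $G\subseteq G'$, $|G|=\Phi_\theta(F)$ and $|G'|\le\Phi_\theta(F')$. Moreover, $w_e(G)=w_e(F)+2\theta\diam F\le3w_e(F)$, so
\[
\sigma_{G'}(e)-\sigma_G(e)\ge\frac{w_e(F)}{3N}\ge\frac{w_e(G)}{9N}.
\]
We conclude by Lemma~\ref{lem:bodies}(ii).
\end{proof}

\begin{proposition}\label{prop:decay}
If $\gamma\ge\gamma_0$, then $\diam F(x,h)\le Ch^\beta$ for all $x\in\R^n$ and $h>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:massZ} and Lemma~\ref{lem:engulf}, $F(x,h)\subseteq F(z,mh)$ for some $z\in X$. We may thus assume that $x\in X$. We may also assume that $h\le\min(1,H,d_Y)$ and that $\delta:=\diam F(x,h)\ge h^{1/4}$, since the estimate is otherwise trivial. Put
\[
\theta=\tfrac12c_0(h/d_Y)^s,\qquad F_0=F(x,h).
\]
Let $J\ge0$ be the least integer such that $L^Jh>c_1\theta\delta$. Since $s\le1/4$, we have $\theta\delta\ge ch^{1/2}$, hence
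\[
J\ge\tfrac12\log_L(1/h)-C.
\]
Repeated use of Proposition~\ref{prop:alt}, always with this $\theta$, produces dual sections
\[
F_0\subseteq F_1\subseteq\dots\subseteq F_J,\qquad F_k=F(x_k,L^kh).
\]
Indeed, \eqref{eq:hyp} holds for every $k<J$, because $L^kh\ge h$ and $\diam F_k\ge\delta$.

Let $J_a$ be the number of steps at which (a) holds. Lemma~\ref{lem:vol} gives $K^{J_a}\le|Y|/|F_0|\le(H/h)^n$, that is, $J_a\le\frac14\log_L(H/h)$. Alternative (b) therefore holds at
\[
J_b\ge J-J_a\ge\tfrac14\log_L(1/h)-C
\]
steps. By Lemma~\ref{lem:Phi},
\[
(1+\eta)^{J_b}(\theta\delta)^n|B(0,1)|\le(1+\eta)^{J_b}\Phi_\theta(F_0)\le\Phi_\theta(F_J)\le(2d_Y)^n|B(0,1)|.
\]
By the definition of $\beta$, this yields $\theta\delta\le Ch^{2\beta}$. Hence $\delta\le Ch^{2\beta-s}\le Ch^\beta$.
\end{proof}

\begin{theorem}\label{thm:holder}
Let $Y$ be convex, let $X$ be of class $C^{0,\gamma}$ with $\gamma_0\le\gamma\le1$, and assume \eqref{eq:dens}. Put $\alpha=\beta/(1-\beta)$. Then the minimal Brenier solution is of class $C^1$ on $\R^n$, and
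\[
|\nabla u(x)-\nabla u(x')|\le C|x-x'|^\alpha\qquad\text{for all }x,x'\in\R^n.
\]
In particular $T\in C^{0,\alpha}(\overline X)$. The numbers $\alpha>0$ and $\gamma_0<1$ depend only on $n$ and $\Lambda$.
\end{theorem}

\begin{proof}
Let $y\in\partial u(x)$ and $y'\in\partial u(x')$. By Proposition~\ref{prop:ext}(iv), both points lie in $F(x,h)$ for every $h>|x-x'|\,|y-y'|$. Proposition~\ref{prop:decay} gives
\[
|y-y'|\le C\big(|x-x'|\,|y-y'|\big)^\beta,
\]
and thus $|y-y'|\le C|x-x'|^\alpha$. The case $x=x'$ shows that $\partial u$ is single-valued.
\end{proof}

\section{Sobolev regularity}\label{sec:sobolev}

We keep the assumptions of Theorem~\ref{thm:holder}. The Hessian $D^2u$ is a measure with values in the nonnegative symmetric matrices, so its total variation is controlled by the measure $\Delta u$. Let $\zeta\ge0$ be a standard cutoff function, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. Theorem~\ref{thm:holder} gives, for every ball,
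\begin{equation}\label{eq:growth}
\Delta u(B(x,r))\le-\int\nabla\zeta\cdot\big(\nabla u-\nabla u(x)\big)\le Cr^{n-1+\alpha}.
\end{equation}

For $x\in X$, consider the section
\[
S(x,h)=\{z\in\R^n:\ u(z)<u(x)+\nabla u(x)\cdot(z-x)+h\}.
\]
Set $r=h^{1/2}$ and $\ell=h^{\alpha/4}$, where $h$ is small enough that $3r\le\ell\le1$. We split $X$ into
\begin{align*}
E_1&=\{x\in X:\ \dist(x,\partial X)\le2\ell\},\\
E_2&=\{x\in X\setminus E_1:\ S(x,h)\not\subseteq B(x,\ell)\},\\
E_3&=X\setminus(E_1\cup E_2).
\end{align*}
The first two sets will be handled by \eqref{eq:growth}, and the third by Theorem~\ref{thm:dfs}.

\subsection{Points with long sections}

The following lemma is a quantitative version of an argument of Mooney \cite[Section 3]{Moo15}, from whom we borrow the device of adding a quadratic function to $u$.

\begin{lemma}\label{lem:long}
The set $E_2$ can be covered by at most $Cr^{1-n}/\ell$ balls of radius $4r$.
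\end{lemma}

\begin{proof}
The map $\Psi(z)=z+\nabla u(z)$ is continuous and injective, and it sends $X$ into the bounded set $X+\oY$. We claim that
\begin{equation}\label{eq:psi}
|\Psi(B(x,2r))|\ge c\,\ell\,r^{n-1}\qquad\text{for all }x\in E_2.
\end{equation}
Granting this, take a maximal $4r$-separated subset of $E_2$. The open balls of radius $2r$ around its points are disjoint and lie in $X$. By \eqref{eq:psi}, there are at most $Cr^{1-n}/\ell$ of them, and the lemma follows.

To prove \eqref{eq:psi}, translate and subtract an affine function, so that $x=0$ and $u\ge u(0)=0$. This only translates the image of $\Psi$. The convex set $P=S(0,h)\cap B(0,2\ell)$ lies in $X$ and contains a segment $[0,\ell e]$ with $|e|=1$.

Let $a+E$ be the John ellipsoid of $\overline P$. Since $0\le u\le h$ on $\overline P$, convexity gives $\nabla u(a+\frac12E)\subseteq2hE^\circ$. Proposition~\ref{prop:ext}(iii) then implies $|E|\le Ch^n/|E|$. Hence $|P|\le Cr^n$.

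Now let $q(z)=u(z)+\frac12|z|^2$ and $\Sigma=\{q<h\}$. Then $\Sigma\subseteq P\cap B(0,\sqrt2\,r)$. The sets $\frac12(\Sigma+3jre)$, for integers $0\le j\le\ell/(3r)$, are pairwise disjoint and contained in $P$. Thus
\[
|\Sigma|\le2^n\,\frac{3r}{\ell}\,|P|\le Cr^{n+1}/\ell.
\]
Let $a'+E'$ be the John ellipsoid of $\overline\Sigma$. Since $0\in\Sigma$, we have $\overline\Sigma\subseteq2nE'$. If $p\in\frac h{4n}(E')^\circ$, the function $q(z)-p\cdot z$ is at least $h/2$ on $\partial\Sigma$ and vanishes at $0$. It therefore has a minimum in $\Sigma$, so $p\in\nabla q(\Sigma)$. Consequently
\[
|\nabla q(\Sigma)|\ge ch^n/|E'|\ge ch^n/|\Sigma|\ge c\,\ell\,r^{n-1},
\]
which proves \eqref{eq:psi}.
\end{proof}

\subsection{Points with interior sections}

\begin{lemma}\label{lem:short}
There is an open set $U_h$ with $E_3\subseteq U_h\subseteq X$ such that $u\in W^{2,1+\eps_0}(U_h)$ and
\[
\int_{U_h}|D^2u|^{1+\eps_0}\le Ch^{-n-4}.
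\]
\end{lemma}

\begin{proof}
Let $x\in E_3$ and $S=S(x,h)$. Then $\overline S\subseteq X$. Since $\nabla u$ takes values in $\oY$,
\[
B\big(x,h/(2d_Y)\big)\subseteq S(x,h/2)\subseteq S\subseteq B(x,1).
\]
By John's lemma there is an affine map $\mathcal A$, with linear part $A$, such that $B(0,1)\subseteq\mathcal A(S)\subseteq B(0,n)$. The inclusions above give $\|A\|\le C/h$ and $\|A^{-1}\|\le1$, hence $|\det A|\ge1$.

By Proposition~\ref{prop:ext}(iii), Theorem~\ref{thm:dfs} applies on $\mathcal A(S)$ to the function $w$ defined by
\[
w(\mathcal Az)=|\det A|^{2/n}\big(u(z)-u(x)-\nabla u(x)\cdot(z-x)-h\big).
\]
Its set $\Omega'$ is $\mathcal A(S(x,h/2))$, and $|D^2u(z)|\le Ch^{-2}|D^2w(\mathcal Az)|$. As $\eps_0\le1$, a change of variables gives
\[
\int_{S(x,h/2)}|D^2u|^{1+\eps_0}\le Ch^{-4}.
\]
The set $E_3$ is covered by at most $Ch^{-n}$ balls of radius $h/(2d_Y)$ centered in $E_3$. We take for $U_h$ their union.
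\end{proof}

\subsection{The global estimate}

\begin{theorem}\label{thm:sobolev}
Let $Y$ be convex, let $X$ be of class $C^{0,\gamma}$ with $\gamma_0\le\gamma\le1$, and assume \eqref{eq:dens}. There exists $\eps>0$, depending only on $n$ and $\Lambda$, such that $T=\nabla u\in W^{1,1+\eps}(X)$ and
\[
\int_X|D^2u|^{1+\eps}\le C.
\]
\end{theorem}

\begin{proof}
A bounded piece of the graph of a $\gamma$-H\"older function is covered by $C\ell^{\gamma-n}$ balls of radius $\ell$. Hence $E_1$ is covered by $C\ell^{\gamma-n}$ balls of radius $4\ell$. Since $1-\gamma\le s\le\alpha/2$, estimate \eqref{eq:growth} bounds their total $\Delta u$-measure by $C\ell^{\alpha/2}=Ch^{\alpha^2/8}$. Likewise, the balls of Lemma~\ref{lem:long} have total measure at most $Cr^\alpha/\ell=Ch^{\alpha/4}$. With $\kappa=\alpha^2/8$, we obtain
\begin{equation}\label{eq:bad}
\Delta u(X\setminus U_h)\le Ch^\kappa.
\end{equation}
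On $U_h$ the Hessian is absolutely continuous. Letting $h\to0$ in \eqref{eq:bad} shows that it has no singular part in $X$, so $u\in W^{2,1}(X)$.

For $M>0$, Lemma~\ref{lem:short} and \eqref{eq:bad} give
\[
I(M):=\int_{X\cap\{|D^2u|>M\}}|D^2u|\le Ch^\kappa+CM^{-\eps_0}h^{-n-4}.
\]
For large $M$, choose $h=M^{-\eps_0/(n+4+\kappa)}$. Then $I(M)\le CM^{-2\eps}$, where
\[
\eps=\frac{\eps_0\kappa}{2(n+4+\kappa)}.
\]
Also $I(M)\le C$ for all $M$, by \eqref{eq:growth}. Therefore
\[
\int_X|D^2u|^{1+\eps}=\eps\int_0^\infty M^{\eps-1}I(M)\,dM\le C.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{A smooth source with a hole}

The planar version of this example appears in \cite{MR24}. Let $X=\{1<|x|<2\}$, let $Y$ be the ball of the same volume centered at $0$, and take constant densities. Then
\[
T(x)=(|x|^n-1)^{1/n}\,\frac x{|x|}.
\]
This map has H\"older exponent exactly $1/n$ along the inner sphere. It belongs to $W^{1,p}(X)$ if and only if $p<n/(n-1)$. So, in contrast with the case of convex sources, no smoothness of the data can give \eqref{eq:main} with $\alpha>1/n$ or with $\eps\ge1/(n-1)$.

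\subsection{A source with a cusp}

For $n\ge3$, some lower bound on $\gamma$ is necessary even for continuity. We use Pogorelov's singular solution, whose relevance to optimal transport is noted in \cite{FJ23}. Write $y=(y',y_n)$, put $q=2-2/n$ and $q'=q/(q-1)$, and choose $b>0$ with $(q-1)(1+b^2)>2qb^2$. On the convex set
\[
Y=\{|y'|<1,\ y_1>0,\ |y_n|<b\},
\]
the function $V(y)=|y'|^q(1+y_n^2)$ is convex, and
\[
\det D^2V=2q^{n-1}(1+y_n^2)^{n-2}\big((q-1)(1+y_n^2)-2qy_n^2\big)
\]
is bounded away from zero and infinity. Let $\nu$ be uniform on $Y$, and put $X=\nabla V(Y)$ and $\mu=(\nabla V)_\sharp\nu$. Then \eqref{eq:dens} holds for some $\Lambda$, and $T=(\nabla V)^{-1}$.

The point $x=\nabla V(y)$ is given by
\[
x'=q(1+y_n^2)|y'|^{q-2}y',\qquad x_n=k(y_n)|x'|^{q'},\qquad k(t)=2t\big(q(1+t^2)\big)^{-q'},
\]
and $k$ is increasing on $[-b,b]$. Thus $\nabla V$ is a homeomorphism from $\oY\setminus\{y'=0\}$ onto $\overline X\setminus\{0\}$ and a local diffeomorphism. It follows that $\partial X$ is Lipschitz away from $0$. Near $0$, the set $X$ is the epigraph
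\[
x_1>\Big(\big(|x_n|/k(b)\big)^{2/q'}-x_2^2-\dots-x_{n-1}^2\Big)_+^{1/2}.
\]
Hence $X$ is of class $C^{0,\gamma}$ with $\gamma=1/q'=(n-2)/(2n-2)$. But every point of the segment $\{y'=0,\ |y_n|\le b\}$ is a limit of values $T(x)$ with $x\to0$. So $T$ has no continuous extension to $\overline X$.

\section{Conclusion}

When the target is convex, a Lipschitz condition on the source is enough for global H\"older and $W^{1,1+\eps}$ estimates in every dimension. The geometry of the source enters only through the possibility of translating mass inside it, and the minimal extension turns this into a volume constraint in the target. Theorem~\ref{thm:holder} also supplies, for Lipschitz sources in any dimension, the $C^1$ regularity of the extension on which the convergence analysis of \cite{BD19} relies in the plane.

The exponents produced by \eqref{eq:const} are very small. We do not know whether, for constant densities and general smooth sources, every $\alpha<1/n$ and $\eps<1/(n-1)$ is admissible. The best value of $\gamma_0$ is also open.

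\appendix
\section{Volume growth of nested convex bodies}

\begin{lemma}\label{lem:bodies}
Let $F\subseteq G$ be convex bodies, let $b$ be the centroid of $F$, and let $K,N\ge1$.
\begin{enumerate}[(i)]
\item If $|G|\le K|F|$, then $G\subseteq b+2^n(n+2)K(F-b)$.
\item If $\sigma_G(e)\ge\sigma_F(e)+w_e(F)/(9N)$ for a unit vector $e$, then $|G|\ge\big(1+(11N)^{-n}\big)|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume that $b=0$. Let $y\in G\setminus\{0\}$, and let $t>0$ be the least number such that $y\in tF$. A supporting hyperplane of $F$ at $y/t$ gives a linear form $\xi$ with $\xi(y)=t$ and $\xi\le1$ on $F$. Since $-F\subseteq nF$, we also have $\xi\ge-n$ on $F$. The sets
\[
\tfrac12\Big(F+\frac{j(n+2)}t\,y\Big),\qquad j=0,1,\dots,\lfloor t/(n+2)\rfloor,
\]
are contained in $G$, and their images under $\xi$ are pairwise disjoint. Hence $|G|\ge2^{-n}t|F|/(n+2)$, which gives $t\le2^n(n+2)K$.

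(ii) Choose $y\in G$ with $e\cdot y=\sigma_G(e)$, and put $t=1/(11N)$. On the set $(1-t)y+tF\subseteq G$, the function $y'\mapsto e\cdot y'$ is at least
\[
\sigma_F(e)+\Big(\frac{1-t}{9N}-t\Big)w_e(F)>\sigma_F(e).
\]
This set is therefore disjoint from $F$, and its volume is $t^n|F|$.
\end{proof}

\begin{thebibliography}{CLLLW26}

\bibitem[AC16]{AC16} E. Andriyanova and S. Chen. Boundary $C^{1,\alpha}$ regularity of potential functions in optimal transportation with quadratic cost. \emph{Anal. PDE} 9, 2016.

\bibitem[BD19]{BD19} J.-D. Benamou and V. Duval. Minimal convex extensions and finite difference discretization of the quadratic Monge-Kantorovich problem. \emph{European J. Appl. Math.} 30, 2019. arXiv:1710.05594.

\bibitem[Bre91]{Bre91} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44, 1991.

\bibitem[Caf92a]{Caf92a} L. A. Caffarelli. The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.} 5, 1992.

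\bibitem[Caf92b]{Caf92b} L. A. Caffarelli. Boundary regularity of maps with convex potentials. \emph{Comm. Pure Appl. Math.} 45, 1992.

\bibitem[Caf96]{Caf96} L. A. Caffarelli. Boundary regularity of maps with convex potentials II. \emph{Ann. of Math.} 144, 1996.

\bibitem[CLLLW26]{CLLLW26} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu. Hausdorff dimension of the singular set in optimal transport. arXiv:2610.28228, 2026.

\bibitem[CLW19]{CLW19} S. Chen, J. Liu and X.-J. Wang. Global regularity of optimal mappings in non-convex domains. \emph{Sci. China Math.} 62, 2019.

\bibitem[CLW21]{CLW21} S. Chen, J. Liu and X.-J. Wang. Global regularity for the Monge-Amp\`ere equation with natural boundary condition. \emph{Ann. of Math.} 194, 2021.

\bibitem[CT25]{CT25} T. C. Collins and F. Tong. Boundary regularity of optimal transport maps on convex domains. Preprint, 2025.

\bibitem[DF13]{DF13} G. De Philippis and A. Figalli. $W^{2,1}$ regularity for solutions of the Monge-Amp\`ere equation. \emph{Invent. Math.} 192, 2013.

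\bibitem[DFS13]{DFS13} G. De Philippis, A. Figalli and O. Savin. A note on interior $W^{2,1+\eps}$ estimates for the Monge-Amp\`ere equation. \emph{Math. Ann.} 357, 2013.

\bibitem[FJ23]{FJ23} A. Figalli and Y. Jhaveri. Regularity properties of monotone measure-preserving maps. arXiv:2305.09001, 2023.

\bibitem[FL09]{FL09} A. Figalli and G. Loeper. $C^1$ regularity of solutions of the Monge-Amp\`ere equation for optimal transport in dimension two. \emph{Calc. Var. Partial Differential Equations} 35, 2009.

\bibitem[JS22]{JS22} Y. Jhaveri and O. Savin. On the regularity of optimal transports between degenerate densities. \emph{Arch. Ration. Mech. Anal.} 245, 2022.

\bibitem[McR26]{McR26} R. McCann and A. Rakshit. Discontinuities in optimal transport between nonconvex domains. arXiv:2611.03950, 2026.

\bibitem[MO21]{MO21} T. Miura and F. Otto. Sharp boundary $\eps$-regularity of optimal transport maps. \emph{Adv. Math.} 381, 2021.

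\bibitem[Moo15]{Moo15} C. Mooney. Partial regularity for singular solutions to the Monge-Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 68, 2015. arXiv:1304.2706.

\bibitem[MR24]{MR24} C. Mooney and A. Rakshit. Sobolev regularity for optimal transport maps of non-convex planar domains. \emph{SIAM J. Math. Anal.} 56, 2024. arXiv:2306.08139.

\bibitem[Sch13]{Sch13} T. Schmidt. $W^{2,1+\eps}$ estimates for the Monge-Amp\`ere equation. \emph{Adv. Math.} 240, 2013.

\bibitem[Sch14]{Sch14} R. Schneider. \emph{Convex Bodies: The Brunn-Minkowski Theory}. Second edition, Cambridge University Press, 2014.

\bibitem[SY20]{SY20} O. Savin and H. Yu. Global $W^{2,1+\eps}$ estimates for Monge-Amp\`ere equation with natural boundary condition. \emph{J. Math. Pures Appl.} 137, 2020.

\bibitem[Urb97]{Urb97} J. Urbas. On the second boundary value problem for equations of Monge-Amp\`ere type. \emph{J. Reine Angew. Math.} 487, 1997.

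\bibitem[Vil03]{Vil03} C. Villani. \emph{Topics in Optimal Transportation}. American Mathematical Society, 2003.

\end{thebibliography}
\end{document}
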